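\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\HD}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\OO}{\mathbb O}
\newcommand{\XX}{\mathbb X}
\newcommand{\x}{\mathbf x}
\DeclareMathOperator{\CFK}{CFK}
\DeclareMathOperator{\CFL}{CFL}
\DeclareMathOperator{\HFK}{HFK}
\DeclareMathOperator{\HFL}{HFL}
\DeclareMathOperator{\CKh}{CKh}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\Cone}{Cone}
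\DeclareMathOperator{\Neg}{neg}
\DeclareMathOperator{\Pos}{pos}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Unblocked skein relations for tangle and link Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petkova and Wong proved an unoriented skein relation for fully blocked tangle Floer homology over $\F_2$. We prove such a relation over $\Z$ with no marking blocked. For links in $S^3$, it gives an exact triangle over $\Z[U,V]$ in which every knot contributes its full knot Floer complex. Iterating the triangle, we show that this complex is obtained from the universal Khovanov complex of the mirror by adding higher differentials. In particular, there are spectral sequences over $\Z$ from reduced Bar-Natan homology to $\HFK^-$ and from reduced Khovanov homology to $\widehat{\HFK}$. The proofs are combinatorial.
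\end{abstract}
\maketitle

\section{Introduction}

\emph{Knot Floer homology} \cite{OS,Ras1} assigns to a knot $K\subset S^3$ a chain complex $\CFK(K)$ over the ring $R=\Z[U,V]$. Setting $V=0$ gives $\HFK^-(K)$, and setting $U=V=0$ gives $\widehat{\HFK}(K)$. The complex $\CFL(L)$ of a link has variables $U_i,V_i$ for each component. We use throughout the description by grid diagrams, with the signs of \cite{MOST}. The relation between these invariants and reduced Khovanov homology is the subject of a conjecture of Rasmussen \cite{Ras2}, extended to links in \cite{BL,BLS}.

\begin{conjecture}\label{conj}
For every field $\F$ and every marked $\ell$-component link $L\subset S^3$,
\[
2^{\ell-1}\dim\widetilde{\Kh}(L;\F)\ \geq\ \dim\widehat{\HFK}(L;\F).
\]
\end{conjecture}

Inequalities of this kind are usually proved by iterating an unoriented skein triangle. Manolescu \cite{Man} found such a triangle for $\widehat{\HFK}$ over $\F_2$, and Wong \cite{Wong} constructed one over $\Z$ using grids. Petkova and Wong \cite{PW} proved a local version in the tangle Floer homology of Petkova and V\'ertesi \cite{PV}. Other local versions are due to Vela-Vick and Wong \cite{VW} and to Zibrowius \cite{Zib}. All of these relations concern blocked theories, and iterating Manolescu's triangle does not produce Khovanov homology \cite{BL}.

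Dowlin \cite{Dow} proved Conjecture~\ref{conj} over $\mathbb Q$, using an oriented cube of resolutions and dividing by $2$. Nahm \cite{N1,N2} proved it over $\F_2$. His work is the closest to ours. By counting holomorphic polygons, he constructs and iterates a skein triangle for a variant of unoriented link Floer homology \cite{OSS}, that is, for the specialization $U_i=V_i$ of the link complex. He asks whether his triangle and spectral sequence exist over $\Z$, and whether they have analogues in grid homology. We construct such analogues over $\Z$, and we also remove the specialization $U=V$.

We begin with tangles. Let $(T_\infty,T_0,T_1)$ be an unoriented skein triple, with arbitrary orientations. As in \cite{PW}, the resolution $T_0$ is the oriented one when the crossing of $T_\infty$ is negative, and we put
\[
e_0=\Neg(T_1)-\Neg(T_0),\qquad e_1=\Neg(T_\infty)-\Neg(T_1),
\]
where $\Neg$ counts negative crossings in diagrams that agree away from the skein crossing. Indices lie in $\Z/3$, with $\infty=2$. Let $\HD_k$ be the Heegaard diagram for $T_k$ used in \cite{PW}.

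Give each marking, whether $O$ or $X$, its own variable, called its \emph{weight}, and let $S$ be the polynomial ring over $\Z$ on the weights. Counting rectangles through all markings defines a bimodule $C(\HD_k)$ over the weighted strand algebras. Its differential squares to a scalar, its \emph{curvature}.

The three diagrams differ only in how four markings, of weights $a_0,a_1,a_2,b$, are divided between two adjacent columns. In $\HD_k$, the right column contains $a_k$ and $b$. The three curvatures are therefore different, and no map between the bimodules can yet have a mapping cone. To correct this, let $K(p,q)$ be the free module on $1,\xi$ with $d\xi=p$ and $d1=q\xi$. Choose any linear form $h\in S$, and put
\begin{equation}\label{eq:Kk}
K_k=K(a_{k+1}+a_{k+2}-h,\ h-a_k-b),\qquad E_k=C(\HD_k)\otimes K_k.
\end{equation}

\begin{theorem}\label{thm:tangle}
The bimodules $E_\infty,E_0,E_1$ have the same curvature. There is a homomorphism $f_0\colon E_0\to E_1$ of $\delta$-degree $(e_0-1)/2$ such that
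\[
E_\infty\simeq\Cone(f_0)\Bigl[\frac{e_1-1}{2}\Bigr]
\]
as $\delta$-graded curved bimodules, linearly over $S$. This holds for each of the types $\mathit{DD}$, $\mathit{DA}$, $\mathit{AD}$, and $\mathit{AA}$.
\end{theorem}

\begin{rmk}
Modulo $2$ and all the weights, Theorem~\ref{thm:tangle} relates two copies of each bimodule in \cite[Theorems~2 and~3]{PW}. In that case the proof also works with one copy, and recovers those theorems; see Section~\ref{sec:gr}.
\end{rmk}

For links, the factors $K_k$ can be eliminated. Let $L$ be an oriented link with a marked point on its first component. Define its \emph{balanced complex} by
\[
\CFL^b(L)=\CFL(L)\big/\bigl(U_i+V_i-U_1-V_1: 2\le i\le\ell\bigr),
\]
and denote its homology by $\HFL^b(L)$. This is a complex over $R$, with $U=U_1$ and $V=V_1$. It is graded by $\delta=M-A+(\ell-1)/2$, and all variables have degree $-1$. For a knot, $\CFL^b(K)$ is the full complex $\CFK(K)$.

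\begin{theorem}\label{thm:link}
Let $(L_\infty,L_0,L_1)$ be an unoriented skein triple of oriented links in $S^3$, whose orientations agree at a marked point away from the crossing. There is an $R$-linear chain map $f\colon\CFL^b(L_0)\to\CFL^b(L_1)$ of degree $(e_0-1)/2$ with $\CFL^b(L_\infty)\simeq\Cone(f)[(e_1-1)/2]$. Hence there is an exact triangle of $R$-modules
\[
\cdots\to\HFL^b_*(L_1)\to\HFL^b_{*+\frac{e_1-1}2}(L_\infty)\to\HFL^b_{*-\frac{e_0+1}2}(L_0)\to\HFL^b_{*-1}(L_1)\to\cdots.
\]
\end{theorem}

\begin{rmk}
The balancing relations cannot be omitted. Two unknots and a two-component unlink form a skein triple. The unknot has homology $R$, while $\CFL$ of the unlink has homology $\Z[U_1,V_1,U_2,V_2]/(U_1V_1-U_2V_2)$, which has infinite rank over $R$.
\end{rmk}

The ring $R$ is also Khovanov's universal Frobenius algebra \cite{Kh}:
\[
R=\Z[h,t][x]/(x^2-hx-t),\qquad x=U,\quad h=U+V,\quad t=-UV.
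\]
Let $(\CKh(D),d_1)$ be the resulting Khovanov complex of a marked diagram $D$, with $R$ acting at the marked point. It has a homological grading $i$ and a quantum grading $q$, and we put $\delta=(q-1)/2-i$. A bar denotes the mirror.

\begin{theorem}\label{thm:kh}
Let $D$ be a diagram of an oriented marked link $L\subset S^3$. There are $R$-linear maps $d_3,d_5,\dots$ on $\CKh(\overline D)$, with $d_r$ of $(i,q)$-degree $(r,2r-2)$, such that $d_1+d_3+d_5+\cdots$ is a differential and
\[
\bigl(\CKh(\overline D),\ d_1+d_3+d_5+\cdots\bigr)\simeq\CFL^b(L)
\]
as $\delta$-graded complexes over $R$.
\end{theorem}

Write $\Kh_R$ for the homology of $(\CKh,d_1)$, and $\widetilde{\BN}$ for reduced Bar-Natan homology.

\begin{corollary}\label{cor:ss}
For every knot $K$ there are $\delta$-graded spectral sequences
\[
\Kh_R(\overline K)\Rightarrow H_*(\CFK(K)),\qquad
\widetilde{\BN}(\overline K)\Rightarrow\HFK^-(K),\qquad
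\widetilde{\Kh}(\overline K)\Rightarrow\widehat{\HFK}(K),
\]
over $\Z[U,V]$, $\Z[U]$, and $\Z$ respectively. The same is true with any commutative ring in place of $\Z$. Moreover, Conjecture~\ref{conj} holds over every field.
\end{corollary}

\begin{rmk}
Theorem~\ref{thm:tangle} concerns Heegaard diagrams: we do not prove that the unblocked bimodules are tangle invariants. Nor do we prove that the higher pages in Corollary~\ref{cor:ss} are invariants, or compare our maps with those of \cite{PW,Dow,N1,N2}. Nahm's triangle holds in every closed $3$-manifold, whereas Theorem~\ref{thm:link} is for $S^3$. An instanton analogue of the first two spectral sequences, in characteristic $2$, is due to Kronheimer and Mrowka \cite{KM}.
\end{rmk}

Our proof counts only rectangles. We present the three bimodules as the cokernels of three maps whose product is a term in the curvature. Several ingredients come from earlier work. Curved link Floer complexes appear in \cite{Zem}, and the monomials $z(p,q)$ of Section~\ref{sec:skein} form a three-vertex version of Zibrowius's peculiar algebra \cite{Zib}. Koszul factorizations entered link homology in \cite{KR}, and the idea of using them to cancel curvature in knot Floer homology is found in \cite{Dow}.

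\subsection*{Organization}
Section~\ref{sec:bg} contains the algebra and the definition of the weighted bimodules. We prove Theorem~\ref{thm:tangle} without gradings in Section~\ref{sec:skein}, and with gradings in Section~\ref{sec:gr}. Section~\ref{sec:bal} describes $\CFL^b$ without reference to an orientation and computes it for unlinks. The remaining results are proved in Section~\ref{sec:cube}.

\section{Background}\label{sec:bg}

\subsection{Algebraic structures}\label{ssec:alg}
Let $S$ be a polynomial ring over $\Z$ on finitely many even variables. A \emph{factorization} with \emph{curvature} $W\in S$ is a $\Z/2$-graded $S$-module with an odd endomorphism $d$ such that $d^2=W$. For a fixed $W$, chain maps, homotopies, and cones are defined as for complexes. Curvatures add under the graded tensor product. We disregard overall shifts of the $\Z/2$-grading.

Our factorizations also have a $\delta$-grading, in which $d$ and the variables have degree $-1$. The shift $[m]$ raises $\delta$ by $m$, and $\Cone(f)$ is graded so that the target of $f$ keeps its grading. The \emph{Koszul factorization} $K(p,q)$ has curvature $pq$. Its generator $\xi$ is odd, and both generators have $\delta=0$.

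We use three standard facts.
\begin{enumerate}
\item[(a)] If $0\to M'\to M\to M''\to0$ splits as a sequence of modules, then $M$ is the cone of the connecting map $M''\to M'$. This map is a homotopy equivalence if $M$ is contractible.
\item[(b)] Both $p$ and $q$ are null-homotopic on $K(p,q)$. If $M$ has curvature $-pq$ and $p$ acts injectively on $M$, then the projection $M\otimes K(p,q)\to M/pM$ is a quasi-isomorphism. Indeed, $pm\mapsto\pm m\xi$ contracts its kernel.
\item[(c)] A quasi-isomorphism between free complexes over a polynomial ring is a homotopy equivalence. Indeed, the cycles of its cone form a module that is its own syzygy, and this module is projective because the ring has finite global dimension.
\end{enumerate}

Let $\A$ be a differential graded algebra that is free over $S$. A factorization \emph{over $\A$} is in addition a right $\A$-module satisfying the Leibniz rule. We regard bimodules as modules over a tensor product of algebras. A type $\mathit{DD}$ structure gives a bimodule that is projective once $d$ is forgotten. A bimodule $M$ with a type $A$ side will be replaced by its bar resolution $\bigoplus_jM\otimes_S\A^{\otimes j}\otimes_S\A$, which amounts to allowing $\A_\infty$ morphisms; see \cite{LOT}. This replacement is exact, preserves $d^2$, and takes $S$-free modules to free $\A$-modules.

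The following lemma is a form of the octahedral axiom.

\begin{lem}\label{lem:alg}
For $k\in\Z/3$, let $Q_k$ be a $\Z/2$-graded $\A$-module with an odd derivation $d$, and let $s_k\colon Q_{k+1}\to Q_k$ be an even injective module map commuting with $d$. Suppose that the cokernels $E_k$ are projective, and that for some $W\in S$,
\[
d^2=W+s_ks_{k+1}s_{k+2}\quad\text{on }Q_k.
\]
Then $E_k$ and $F_k=Q_k/s_ks_{k+1}Q_{k+2}$ have curvature $W$, and $F_k$ is the cone of a map $f_k\colon E_k\to E_{k+1}$. There is a homotopy equivalence $F_k\to E_{k+2}$ whose restriction to $E_{k+1}$ is $f_{k+1}$. There is also a homotopy equivalence $E_{k+2}\to F_k$ whose projection to $E_k$ is $f_{k+2}$.
\end{lem}

\begin{proof}
The curvatures are clear. Define $f_k$ to be the connecting map of
\[
0\to E_{k+1}\xrightarrow{s_k}F_k\to E_k\to0.
\]
Put $w=s_ks_{k+1}s_{k+2}$ and $Z_k=Q_k/wQ_k$. The module $Z_k$ is an iterated extension of the $E_j$, so it is projective. Choose an even section $\iota\colon Z_k\to Q_k$, and write $d\iota-\iota d=w\eta$. Then
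\[
w(d\eta+\eta d)=d^2\iota-\iota d^2=w\iota.
\]
Since $w$ is injective, $d\eta+\eta d=\iota$. Projecting to $Z_k$ shows that $Z_k$ is contractible. The two equivalences are the connecting maps, for compatible splittings, of
\[
0\to E_{k+2}\xrightarrow{s_ks_{k+1}}Z_k\to F_k\to0
\quad\text{and}\quad
0\to F_k\xrightarrow{s_{k+2}}Z_{k+2}\to E_{k+2}\to0.\qedhere
\]
\end{proof}

\subsection{Counting rectangles}
Call a Heegaard diagram, possibly bordered, \emph{grid-like} if its curves are oriented so that each $\alpha$-curve meets each $\beta$-curve at most once, and positively. We draw the $\alpha$-curves as horizontal and the $\beta$-curves as vertical. Certain quadrilateral regions, called \emph{squares}, carry weights in a commutative ring, and all other regions are forbidden. A \emph{closed row} or \emph{closed column} is an annulus formed by a horizontal or vertical cycle of squares. The weight $w(r)$ of a union $r$ of squares is the product of their weights.

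A \emph{state} is a set of intersection points with one point on each circle and at most one on each arc. A \emph{rectangle out of} $\x$ is an embedded rectangle of squares that meets $\x$ exactly in its southwest and northeast corners. It leads to the state $r(\x)$ that uses the other two corners instead.

For signs we use the spin extension of the symmetric group, following Gallais \cite{Gal}. Order the horizontal curves and the vertical curves. A state with $m$ points then defines a permutation $\pi\in S_m$, from the occupied horizontal curves to the occupied vertical ones. In the real Clifford algebra on anticommuting generators $\gamma_i$ with $\gamma_i^2=-1$, the elements $-1$ and $\tau_{ij}=(\gamma_i-\gamma_j)/\sqrt2$ generate a double cover of $S_m$.

Let $C$ be generated by states together with a lift $\tilde\pi$, where changing the lift negates the generator. The parity $|\x|$ is that of $\pi$. If the left and right sides of $r$ lie on the $i$th and $j$th occupied vertical curves, give $r(\x)$ the lift $\tau_{ij}\tilde\pi$. Put
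\[
\partial\x=\sum_rw(r)\,r(\x).
\]

\begin{lem}\label{lem:square}
For any weights,
\[
\partial^2=\sum_{\text{closed rows }r}w(r)-\sum_{\text{closed columns }r}w(r).
\]
\end{lem}

\begin{proof}
We follow the argument for grids in \cite[Section~2.2]{MOST}. Two consecutive rectangles move four, three, or two points. In the first case they can be performed in the opposite order, and the two elements $\tau$ anticommute.

In the second case they form an L, which has exactly one other decomposition into two rectangles. These are again embedded: a side that wrapped around a circle would meet the state a second time, and two curves meet at most once. Let $i,j,k$ be the three vertical curves of the L, from left to right. One decomposition uses $\mu=\tau_{ij}$ and $\nu=\tau_{jk}$. The other uses one of these together with $\theta=\tau_{ik}=\mu+\nu$. From $\mu^2=\nu^2=\theta^2=-1$ we get
\[
\theta\mu=\nu\theta=-\mu\nu,\qquad\mu\theta=\theta\nu=-\nu\mu,
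\]
so the two decompositions cancel.

In the third case they form an annulus. It has width one, since a circle in its interior would carry a point of the state. Each closed row or column arises exactly once. A row has sign $\tau_{ji}\tau_{ij}=1$, and a column has sign $\tau_{ij}^2=-1$.
\end{proof}

On a toroidal grid, these computations say that our signs form a sign assignment in the sense of \cite[Section~4]{MOST}.

\subsection{Tangle Floer homology}
Once the forbidden regions are removed, a tangle diagram $\HD$ of \cite{PV,PW} is a chain of planar grids. Each two consecutive grids form a cylinder, closing up alternately their vertical and their horizontal lines. Orienting the curves successively along the chain makes $\HD$ grid-like. Each closed row or column contains two markings, and each row that ends on the boundary contains one. Give the markings their weights, and give the unmarked squares weight $1$. This defines the factorization $C(\HD)$.

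Consider an end of the chain with $m+1$ horizontal arcs, ordered consecutively from the bottom, and let $w_1,\dots,w_m$ be the weights of the rows between them. The \emph{weighted strand algebra} $\A$ is spanned by the partial bijections of $\{0,\dots,m\}$, with lifts as above. The product concatenates strands and multiplies lifts. It vanishes if the endpoints do not match or if two strands cross twice. A strand that crosses the level $j-\frac12$ twice contributes a factor $w_j$.

A generator $a\in\A$ acts on a state by sliding the points on these arcs vertically, and by multiplying the lift on the right. The result is zero if the occupied arcs do not match, or if $a$ reverses the order of two points one of which is northeast of the other. A point that moves up through a row contributes the weights to its right in that row. A point that moves down contributes those to its left.

As a right module, $\A$ is itself the module of a planar grid with $w_1,\dots,w_m$ on the antidiagonal, the vertical lines being ordered from the right. This defines $\partial$ on $\A$.

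\begin{lem}
The map $\partial$ makes $\A$ a differential graded algebra, and makes $C(\HD)$ a factorization over $\A$.
\end{lem}

\begin{proof}
We must show that $\partial(\x a)=(\partial\x)a+(-1)^{|\x|}\x\,\partial a$, both in $C(\HD)$ and in $\A$. We may invert the weights. Then $\A$ is generated by the idempotents and by two kinds of elements, and it suffices to check these.

The first kind moves one strand to a vacant adjacent height. Here $\partial a=0$. Sliding gives a bijection between the rectangles out of $\x$ and those out of $\x a$, which preserves the signs and the total region covered.

The second kind crosses two strands at heights $j-1$ and $j$, with lift $\tau_{i,i+1}$, where the lower strand is the $i$th. Close up row $j$ by attaching a band, and give the new square a formal weight $u$. Since
\[
\tau_{\pi(i)\pi(i+1)}\tilde\pi=(-1)^{|\x|}\tilde\pi\,\tau_{i,i+1},
\]
the coefficient of $u$ in the new rectangle count is $\x\mapsto(-1)^{|\x|}\x a$, on states matching $a$. The coefficient of $u$ in Lemma~\ref{lem:square} now gives $\partial(\x a)=(\partial\x)a+(-1)^{|\x|}w_j\x$. Taking $\x$ to be an idempotent of $\A$ identifies $\partial a$ with $w_j$ times that idempotent, as required.
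\end{proof}

The actions at the two ends commute in the graded sense, so $C(\HD)$ is a type $\mathit{AA}$ bimodule. To give an end type $D$, attach to it the grid of the algebra, with new variables as weights. The free arcs are then vertical, and the algebra acts on the left in the same way, with rows and columns interchanged. The rectangles in the extended diagram account for the seven kinds of domains in \cite[Section~2.2]{PW}. We write $C(\HD)$ for any of the four types. Modulo $2$, setting the weights of the $X$'s to zero gives the minus bimodule, and setting all weights to zero gives the fully blocked one.

States and algebra generators have the grading $\delta=M-A$ of \cite{PW}. The computation in \cite[Lemma~4.2]{PW}, applied in each cylinder, shows that a rectangle containing $j$ markings changes the degree of a state by $j-1$. Thus $\partial$ has degree $-1$.

\section{The unoriented skein relation}\label{sec:skein}

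We treat tangle diagrams and toroidal grids together.

\begin{defn}
A \emph{site} consists of a vertical circle $\beta$, closed columns on its left and right, and the four markings in these columns, which lie in distinct rows. One marking, of weight $b$, stays in the right column. The other three, $m_0,m_1,m_2$, have weights $a_0,a_1,a_2$ and occur in this cyclic order going down $\beta$. The diagram $\HD_k$ has $m_k$ in the right column and $m_{k+1},m_{k+2}$ in the left.
\end{defn}

The diagrams of Theorem~\ref{thm:tangle} have this form. In \cite[Figure~4.2]{PW} the fixed marking is $X_2$, and $(m_0,m_1,m_2)=(X_3,X_1,X_4)$.

We first combine the three diagrams. Let
\[
B=S[\lambda_j,\rho_j:j\in\Z/3]/(\lambda_j\rho_j-a_j),\qquad
\lambda=\lambda_0\lambda_1\lambda_2,\quad\rho=\rho_0\rho_1\rho_2.
\]
This is again a polynomial ring. Remove $m_j$, and give the squares immediately left and right of $\beta$ in its row the weights $\lambda_j$ and $\rho_j$. Let $\widetilde C$ be the resulting free $B$-module with its rectangle count. The weights of the rows, and hence the algebras, are unchanged. By Lemma~\ref{lem:square},
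\begin{equation}\label{eq:curv}
\partial^2=W'-\lambda-b\rho,
\end{equation}
where $W'\in S$ comes from the rows and the other columns. The $S$-algebra map
\[
\ev_k\colon B\to S,\qquad \lambda_k,\rho_{k+1},\rho_{k+2}\mapsto1,
\]
specializes $\widetilde C$ to $C(\HD_k)$.

For integers $p,q$, with subscripts read modulo $3$, define
\[
z(p,q)=\begin{cases}\lambda_p\lambda_{p+1}\cdots\lambda_{q-1}&\text{if }q\ge p,\\
\rho_q\rho_{q+1}\cdots\rho_{p-1}&\text{if }q\le p.\end{cases}
\]
Then $z(p+3,q+3)=z(p,q)$. The product $z(p,q)z(q,q')$ is $z(p,q')$ times a monomial in the $a_j$, and this monomial is $1$ if $q$ lies weakly between $p$ and $q'$. For fixed $p$, the $z(p,q)$ are linearly independent over $S$.

Write $\hgt(\x)=j\in\Z/3$ if the point of $\x$ on $\beta$ lies between the rows of $m_{j-1}$ and $m_j$. Define
\[
P_k=\operatorname{span}_S\{z(k,p)\,\x:\ p\equiv\hgt(\x)\bmod3\}\subset\widetilde C,
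\qquad s_k=\rho_{k+1}\rho_{k+2}-\lambda_k.
\]

\begin{lem}\label{lem:res}
The submodule $P_k$ is preserved by $\partial$, by the algebras, and by multiplication by $\lambda$ and $\rho$. The sequence
\[
0\to P_{k+1}\xrightarrow{s_k}P_k\xrightarrow{\ev_k}C(\HD_k)\to0
\]
is exact.
\end{lem}

\begin{proof}
A rectangle with its left side on $\beta$ moves the point on $\beta$ upward. It covers $\rho_j$ exactly when that point passes the row of $m_j$, and it covers no $\lambda_j$. A rectangle with its right side on $\beta$ moves the point downward and covers the corresponding $\lambda_j$. Any other rectangle covers both or neither of $\lambda_j$ and $\rho_j$. So if $p\equiv\hgt(\x)$, then $w(r)\in S\,z(p,q)$ for some $q\equiv\hgt(r(\x))$. The same reasoning applies to the sliding that defines the algebra actions. Since also $\lambda=z(p,p+3)$ and $\rho=z(p,p-3)$, the first assertion follows.

We have $s_k=z(k,k-2)-z(k,k+1)$. Therefore
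\begin{equation}\label{eq:rel}
s_k\,z(k+1,p)=\mu\,z(k,p-3)-\nu\,z(k,p)
\end{equation}
for monomials $\mu,\nu\in S$, with $\mu=1$ if $p\le k+1$ and $\nu=1$ if $p\ge k+1$. Thus $s_k$ maps $P_{k+1}$ into $P_k$. It is injective because $B$ is a domain, and $\ev_k(s_k)=0$. By \eqref{eq:rel}, the cokernel is spanned by the elements $z(k,p)\x$ with $p\in\{k-2,k-1,k\}$. There is one of these for each state, and $\ev_k$ sends it to $\x$. Hence $\ev_k$ is an isomorphism on the cokernel.
\end{proof}

\begin{prop}\label{prop:main}
At any site, the factorizations $E_k$ of \eqref{eq:Kk} arise as in Lemma~\ref{lem:alg}. In particular, $E_{k+2}\simeq\Cone(f_k\colon E_k\to E_{k+1})$, ignoring the $\delta$-grading.
\end{prop}

\begin{proof}
Let $\epsilon_1,\epsilon_2$ be the first two elementary symmetric polynomials in $a_0,a_1,a_2$. We have $\rho_ks_k=\rho-a_k$ and $a_0a_1a_2=\lambda\rho$. Multiplying over $k$ and dividing by $\rho$ gives
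\begin{equation}\label{eq:sss}
s_0s_1s_2=\rho^2-\epsilon_1\rho+\epsilon_2-\lambda.
\end{equation}
Put
\[
Q_k=P_k\otimes_{S[\rho]}K(\epsilon_1-\rho-h,\ h-\rho-b).
\]
By \eqref{eq:curv} and \eqref{eq:sss}, on $Q_k$ we have
\begin{align*}
d^2&=W'-\lambda-b\rho+(\epsilon_1-\rho-h)(h-\rho-b)\\
&=\bigl(W'-\epsilon_2+(\epsilon_1-h)(h-b)\bigr)+s_0s_1s_2.
\end{align*}
The first summand lies in $S$. Since $\ev_k(\rho)=a_k$, Lemma~\ref{lem:res} identifies $Q_k/s_kQ_{k+1}$ with $C(\HD_k)\otimes K_k=E_k$. This is projective for a toroidal grid and for type $\mathit{DD}$. For the other types, it becomes projective on passing to bar resolutions.
\end{proof}

\section{Gradings}\label{sec:gr}

Let $\delta_k(\x)$ be the degree of a state in $\HD_k$. On a toroidal grid of size $n$, our normalization is
\begin{equation}\label{eq:delta}
\delta(\x)=\tfrac12\bigl(M_\OO(\x)+M_\XX(\x)+n-1\bigr),\qquad M_\OO(\x)=\JJ(\x-\OO,\x-\OO)+1,
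\end{equation}
and similarly for $M_\XX$. Here $\JJ$ is the symmetric bilinear form of \cite{MOST}. On two points of a fundamental domain, it equals $\frac12$ if one is strictly northeast of the other, and $0$ otherwise.

\begin{lem}\label{lem:ck}
There are constants $c_k$ such that $\delta_{k+1}(\x)-\delta_k(\x)$ equals $c_k+1$ if $\hgt(\x)=k+1$, and equals $c_k$ otherwise. For the diagrams of Theorem~\ref{thm:tangle}, we have $c_0=(e_0-1)/2$ and $c_1=(e_1-1)/2$. For toroidal grids in which each marking has the same label, $O$ or $X$, in $\HD_k$ and $\HD_{k+1}$, we have $c_k=-1/2$.
\end{lem}

\begin{proof}
For tangles with compatible orientations, the differences are listed in \cite[Table~4.1]{PW}. They have the stated form with $c_k=-1/2$, which is also the degree of the skein maps of \cite{PW}. Changing orientations adds the same constant to both numbers \cite[Lemma~4.1]{PW}. The values of $c_k$ in general are therefore the degrees given in \cite[Proposition~4.5]{PW}.

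For a toroidal grid, \eqref{eq:delta} depends on $\x$ only through $\JJ(\x,\x)-\JJ(\x,\OO\cup\XX)$. Choose a fundamental domain with $\beta$ in its interior and with $m_k$ above $m_{k+1}$. Passing to $\HD_{k+1}$ moves $m_k$ left and $m_{k+1}$ right across $\beta$. This lowers $\JJ(\x,\OO\cup\XX)$ by $1$ if the point on $\beta$ lies between their rows, and leaves it unchanged otherwise. If the labels agree in the two grids, then $m_k$ and $m_{k+1}$ have the same label, and the other two markings at the site have the other label. So $\JJ(\OO,\OO)+\JJ(\XX,\XX)$ drops by $1$, and $c_k=-1/2$.
\end{proof}

\begin{prop}\label{prop:deg}
The maps and equivalences in Proposition~\ref{prop:main} can be chosen homogeneous, with $\deg f_k=c_k$.
\end{prop}

\begin{proof}
Extend $\delta_k$ to $\widetilde C$ by giving each $\lambda_j$ and $\rho_j$ the degree of its image under $\ev_k$. Then $\ev_k$ has degree $0$, while $\partial$ and $\rho$ have degree $-1$. Every $s_j$ is homogeneous because $\rho_js_j=\rho-a_j$, and $s_k$ has degree $0$.

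Let $\chi(p)$ be $1$ if $p\equiv k+1$, and $0$ otherwise. Checking on the variables shows that $\delta_{k+1}-\delta_k$ equals $\chi(j)-\chi(p)$ on $z(j,p)$. By Lemma~\ref{lem:ck}, it therefore equals the constant $c_k+\chi(j)$ on all of $P_j$. So the gradings on each $Q_j$ agree up to shifts, and all splittings in Lemma~\ref{lem:alg} may be chosen homogeneous.

The map $f_k$ lifts an element to $Q_k$, takes the commutator of the lift with $d$, and divides by $s_k$. This lowers $\delta_k$ by $1$. Passing from $\delta_k$ to $\delta_{k+1}$ on $Q_{k+1}$ then adds $c_k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangle}]
Apply Proposition~\ref{prop:main}. The map $f_0$ has degree $c_0$. The equivalence $\Cone(f_0)\to E_\infty$ restricts to $f_1$ on $E_1$, so it has degree $c_1$. These numbers are given by Lemma~\ref{lem:ck}.
\end{proof}

\begin{rmk}
The sequence in Lemma~\ref{lem:res} splits over $S$, so it stays exact modulo $2$ and the weights. In that case $(\partial+\rho)^2=\lambda+\rho^2=s_0s_1s_2$. No $\Z/2$-grading is needed in characteristic $2$, so Lemma~\ref{lem:alg} applies to $(P_k,\partial+\rho)$ with no Koszul factor. The cokernels are the fully blocked bimodules, and we recover \cite[Theorems~2 and~3]{PW}.
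\end{rmk}

\section{The balanced link complex}\label{sec:bal}

Let $G$ be a toroidal grid of size $n$ for an oriented $\ell$-component link $L$, with vertical segments passing over horizontal ones. Let $W_G$ be the curvature of $C(G)$. We place the marked point in a row, and let $U,V\in S$ be the weights of the $O$ and the $X$ in that row.

The complex $\CFL(L)$ is obtained from $C(G)$ by giving all the $X$'s on the $i$th component the same weight $V_i$. The weight of one $O$ on that component is $U_i$. This is the filtered complex $C^-(G)$ of \cite{MOST}, with the $V_i$ recording the Alexander filtrations. In this notation, \cite[Theorem~1.2]{MOST} states that the graded quasi-isomorphism type of $\CFL(L)$ over
\[
P=\Z[U_1,V_1,\dots,U_\ell,V_\ell]
\]
is an invariant of $L$. Since $\CFL(L)$ is free over $P$, the same holds for $\CFL^b(L)$.

The \emph{sum} of a row or column is the sum of the weights of its two markings. Let $N(G)$ be the group of linear forms spanned by all differences of these $2n$ sums. Modulo $N(G)$, all the sums equal one form $h$. The $O$'s on the $i$th component then have a common weight $x_i$, and the $X$'s have weight $h-x_i$. The linear forms modulo $N(G)$ are a free abelian group on $h,x_1,\dots,x_\ell$.

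\begin{defn}
A factorization $K=\bigotimes_{j=1}^{n-1}K(p_j,q_j)$ is \emph{admissible} for $G$ if it has curvature $-W_G$ and the linear forms $p_j,q_j$ span $N(G)$.
\end{defn}

This definition does not involve the orientation of $L$.

\begin{prop}\label{prop:bal}
Admissible factorizations exist, and any two are isomorphic, preserving $\delta$. If $K$ is admissible, then $\CC(G)=C(G)\otimes K$ is quasi-isomorphic to $\CFL^b(L)$ over $S$, and homotopy equivalent to it over $R$.
\end{prop}

\begin{proof}
List the weights along a component as $u_1,v_1,\dots,u_m,v_m$, where $u_j$ belongs to an $O$, and $v_j$ lies in the row of $u_j$ and the column of $u_{j+1}$. This component contributes
\begin{equation}\label{eq:hyp}
\sum_{j=1}^mv_j(u_j-u_{j+1})=\sum_{j=2}^m(v_j-v_1)(u_j-u_{j+1})
\end{equation}
to $W_G$. Take the factors $K(v_j-v_1,u_{j+1}-u_j)$ for $2\le j\le m$. For each unmarked component, take also $K(u_1+v_1-U-V,0)$. The product of these $n-1$ factors is admissible. Their first entries are part of a basis of the linear forms, and dividing $C(G)$ by them gives $\CFL^b(L)$. For this $K$, the last assertion follows from facts (b) and (c) of Section~\ref{ssec:alg}.

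It remains to prove uniqueness. Let $\Gamma=\Z^{2n}$ be the lattice of integer values of the weights, and let $H=\Z^{2n-2}$ carry the hyperbolic quadratic form $\mathsf q$. An admissible $K$ gives a map
\[
\phi=(p_j,q_j)_j\colon\Gamma\to H,\qquad\mathsf q\circ\phi=-W_G.
\]
Its kernel is the annihilator $\Delta$ of $N(G)$, of rank $\ell+1$. Its image is a direct summand, because $N(G)$ is a direct summand of the linear forms.

Write $\Gamma=\Gamma_1\oplus\Gamma_0$. Here $\Gamma_1$ is defined by $u_1=v_1=0$ on each component, and $\Gamma_0\supset\Delta$ by requiring the $u_j$ to be equal and the $v_j$ to be equal on each component. By \eqref{eq:hyp}, the form $W_G$ is pulled back from $\Gamma/\Gamma_0$ and is unimodular on $\Gamma_1$. Thus $H=\phi(\Gamma_1)\perp H'$, where $H'$ is unimodular of rank $2\ell-2$. It contains $\phi(\Gamma_0)$ as a direct summand of rank $\ell-1$ on which $\mathsf q$ vanishes.

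Fix a basis of $\Gamma_0/\Delta$, and let $g_i$ be its image. Choose $g_i'\in H'$ with $\langle g_i,g_j'\rangle=\delta_{ij}$, and replace $g_i'$ by
\[
g_i'-\mathsf q(g_i')g_i-\sum_{j<i}\langle g_i',g_j'\rangle g_j.
\]
Then the $g_i,g_i'$ form a hyperbolic basis of $H'$. Comparing these bases shows that the maps $\phi$ of any two admissible factorizations differ by an isometry of $H$.

Now $K=S\otimes\Lambda^*\Z^{n-1}$, and its differential is Clifford multiplication by $\phi$. The Clifford algebra of $H$ is the full endomorphism ring of $\Lambda^*\Z^{n-1}$. Every automorphism of a matrix ring over $\Z$ is inner, so the isometry is implemented by an invertible integer matrix. Conjugation by this matrix preserves the $\Z/2$-grading of the Clifford algebra, so the matrix is even or odd. It is the required isomorphism. It preserves $\delta$ because all generators of $K$ have degree $0$.
\end{proof}

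Let $J(G)\subset S$ be the ideal generated by $N(G)$ and the differences $w(r)-w(r')$ of weights of rows. A row on the $i$th component has weight $x_i(h-x_i)$ modulo $N(G)$. Therefore
\[
S/J(G)=\Z[h,t][x_1,\dots,x_\ell]/(x_i^2-hx_i-t)=R^{\otimes\ell},
\]
where the tensor product is over $\Z[h,t]$.

\begin{lem}\label{lem:unlink}
If $L$ is an unlink, then $H_*(\CC(G))\cong S/J(G)$ as an $S$-module, with generator in degree $(\ell-1)/2$.
\end{lem}

\begin{proof}
We first compute $H_*(\CFL(L))$ over $P$. By invariance, we may use the grid made of $\ell$ diagonal $2\times2$ blocks, with the $O$'s on the main diagonal. The formula for the Alexander gradings in \cite{MOST} gives $A_i(\x)=-1$ if $\x$ contains the center of the $i$th block, and $A_i(\x)=0$ otherwise.

The complex $\widehat C=\CFL(L)\otimes_P\Z$ is thus supported where all $A_i\le0$. It has $\ell$ remaining variables, one for each block. These are null-homotopic on $\widehat C$ and on its quotients by variables, as one sees by differentiating $\partial^2=W_G$ with respect to the weight of an $X$. Divide by them one at a time. The long exact sequences show that $H_*(\widehat C)$, with every $A_i$ lowered by $1$, is a quotient of the homology of the fully blocked complex. That complex has all $A_i\ge-1$. Hence $H_*(\widehat C)$ is concentrated in Alexander multidegree $0$.

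Let $C_0\subset\CFL(L)$ be the part of multidegree $0$, where $V_i$ raises $A_i$ by $1$. It is a complex over $P_0=\Z[U_1V_1,\dots,U_\ell V_\ell]$. Since all states have $A_i\le0$, setting $V_i=1$ identifies $C_0$ with the unfiltered complex $C^-(G)$, which does not depend on the $X$'s. Moving the $X$'s gives a grid for the unknot, which we can compare with the $2\times2$ grid. It follows that
\[
H_*(C_0)=P_0/(U_iV_i-U_1V_1),
\]
generated in Maslov degree $0$, and so in $\delta$-degree $(\ell-1)/2$.

Consider the natural map $P\otimes_{P_0}C_0\to\CFL(L)$. Modulo the variables of $P$, it is the projection of $C^-(G)/(U_1,\dots,U_\ell)$ onto its graded piece of multidegree $0$, followed by the inclusion of this piece in $\widehat C$. The other graded pieces are acyclic, and only finitely many occur in each Maslov degree. So both maps are quasi-isomorphisms. The cone of the natural map is therefore acyclic modulo the variables. It is free over $P$ and bounded above in $\delta$, so it is acyclic. As $P$ is free over $P_0$, we obtain
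\[
H_*(\CFL(L))\cong P/(U_iV_i-U_1V_1).
\]

The ring $P$ is free over the polynomial ring on the $U_i+V_i$ and the $U_iV_i$. Hence the balancing relations form a regular sequence on this module, and $\HFL^b(L)$ is its quotient $R^{\otimes\ell}$. For an arbitrary grid $G$ of $L$, the group $N(G)$ acts as zero on $H_*(\CC(G))$ by fact (b). This determines the action of all of $S$.
\end{proof}

\section{The cube of resolutions}\label{sec:cube}

Let $D$ be a marked diagram of $L$ with $c$ crossings. By a planar isotopy, bring each crossing into the following form. Four horizontal segments enter from the left and end, from top to bottom, at corners $m_*,m_1,m_2,m_0$. One vertical segment joins $m_*$ to $m_2$. Just to its left, another joins $m_1$ to $m_0$, passing over the segment that ends at $m_2$.

Make the rest of $D$ rectilinear and generic, and move the two vertical segments at each crossing close together. The result is a grid $G$ with a site at each crossing, whose fixed marking is $m_*$. For $\mathbf k\in(\Z/3)^c$, let $G_{\mathbf k}$ have configuration $k_v$ at the site $v$. Thus $G=G_{(2,\dots,2)}$. Configuration $0$ consists of two nested arcs, and configuration $1$ of two arcs one above the other. Configuration $0$ is the oriented resolution exactly when the crossing is negative. So for $I\in\{0,1\}^c$, the grid $G_I$ depicts the $I$-resolution of $\overline D$, in Khovanov's convention.

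Let $\sigma_1,\dots,\sigma_n$ be the row sums, which do not depend on $\mathbf k$. Let $K_{k,v}$ be the factor \eqref{eq:Kk} at the site $v$, with $h=\sigma_v$.

\begin{lem}\label{lem:K}
There is a factorization $K'$ such that $K'\otimes\bigotimes_vK_{k_v,v}$ is admissible for $G_{\mathbf k}$, for every $\mathbf k$.
\end{lem}

\begin{proof}
If $\kappa_1,\dots,\kappa_n$ are the column sums, then $\sum\kappa_j=\sum\sigma_j$ and
\[
-W_{G_{\mathbf k}}=\tfrac12\sum\kappa_j^2-\tfrac12\sum\sigma_j^2.
\]
Consider the following move on a list of linear forms: replace two entries $y,y'$ by $g$ and the \emph{remainder} $y+y'-g$, and record the factor $K(y-g,g-y')$. The curvature of this factor is the amount by which half the sum of squares of the list decreases. Modulo its two entries, all four forms involved are equal.

Start with the list of column sums. At each site $v$, apply the move to the left and right columns with $g=\sigma_v$. This records $K_{k_v,v}$. Apart from $\sigma_1,\dots,\sigma_c$, the list now has $n-c$ entries, none depending on $\mathbf k$. Combine the first two of these with $g=\sigma_{c+1}$, then the remainder and the third with $g=\sigma_{c+2}$, and so on. The last remainder is $\sigma_n$. Let $K'$ be the product of these last $n-c-1$ factors.

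Altogether we have $n-1$ factors, whose curvatures add up to $-W_{G_{\mathbf k}}$. Their entries lie in $N(G_{\mathbf k})$, and modulo these entries all row and column sums are equal. So the entries span $N(G_{\mathbf k})$.
\end{proof}

We use these factorizations to define the complexes $\CC(G_{\mathbf k})$. Write $\Pos(D)$ for the number of positive crossings.

\begin{lem}\label{lem:cube}
The complex $\CC(G)$ is homotopy equivalent over $S$ to a complex
\[
F=\bigoplus_{I\in\{0,1\}^c}\CC(G_I)
\]
whose differential maps the summand $I$ to the summands $I'\ge I$. Its diagonal parts are the differentials of the summands, and its edge parts are the maps $f_0$ of Proposition~\ref{prop:main}. The grading of each summand is shifted by a constant. For the oriented resolution, this constant is $(\Neg(D)-\Pos(D))/2$.
\end{lem}

\begin{proof}
Carry out the construction of Section~\ref{sec:skein} at all sites at once, with separate variables for each site. Let $P_{\mathbf k}$ be spanned by the elements $\prod_vz_v(k_v,p_v)\,\x$ with $p_v\equiv\hgt_v(\x)$. Let $Q_{\mathbf k}$ be its tensor product with $K'$ and with one Koszul factor for each site, as in the proof of Proposition~\ref{prop:main}. That proof and Lemma~\ref{lem:K} give
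\[
d^2=\sum_vs_{0,v}s_{1,v}s_{2,v}.
\]

As an $S$-module, $Q_{\mathbf k}$ is a direct sum of tensor products with one factor for each site, and $s_{k,v}$ acts on the $v$th factor. We may therefore pass to a quotient of type $E_k$ or $F_k$ at each site independently, and all these quotients are free. If we do so at every site except $v$, then Lemma~\ref{lem:alg} applies at $v$, with $W=0$.

The quotient of type $E_2$ at every site is $\CC(G)$. Let $F$ be the quotient of type $F_0$ at every site. Applying Lemma~\ref{lem:alg} one site at a time gives $F\simeq\CC(G)$. Splitting $F_0$ as $E_0\oplus E_1$ in each tensor factor gives the stated form of $F$.

At each step, choose the splittings on the $v$th tensor factor alone. The equivalence then respects the filtrations at the other sites, and induces the one-site equivalences on the subquotients. Follow the subquotient in which the sites already treated have their oriented resolutions, so that all markings keep their labels. At a positive crossing, use the equivalence $F_0\to E_2$, which restricts to $f_1$. At a negative crossing, use $E_2\to F_0$, which projects to $f_2$. In either case the degree is $-1/2$, by Lemma~\ref{lem:ck} and Proposition~\ref{prop:deg}. Thus a positive crossing contributes $-1/2$ to the shift, and a negative crossing contributes $1/2$.
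\end{proof}

To identify the edge maps, we use other labels for the markings. Orient the edges of $D$ as the boundary of the black regions in a checkerboard coloring, chosen to agree with $L$ at the marked point. This orients all the $G_I$, and each marking has the same label in all of them. By Lemma~\ref{lem:unlink}, $H_*(\CC(G_I))$ is the tensor power of $R$ that $\CKh(\overline D)$ assigns to $I$. An $O$ acts as the variable $x$ of its circle, and an $X$ acts as $h-x$. The Khovanov edge maps are then the $S$-linear maps given by
\begin{equation}\label{eq:khmaps}
1\mapsto1\quad\text{for a merge},\qquad1\mapsto x_1+x_2-h\quad\text{for a split},
\end{equation}
where $x_1,x_2$ belong to the two circles involved.

\begin{lem}\label{lem:edge}
On homology, each edge map of $F$ is the Khovanov edge map, up to sign.
\end{lem}

\begin{proof}
Of the two grids joined by the edge, let $G_+$ have more circles and $G_-$ fewer. Let $G_\times$ be the third grid at this site. It depicts a diagram with one crossing, and hence an unlink. Denote the three homologies by $H_+,H_-,H_\times$. They form an exact triangle of $S$-modules, by Proposition~\ref{prop:main}.

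In $G_+$, the two columns at the site lie on different circles. Along each circle, the row sums and the column sums have the same total. Hence $N(G_+)$ is spanned by differences that do not involve these two columns, and so it is contained in $N(G_-)$ and in $N(G_\times)$. Modulo $N(G_+)$, the four weights at the site are $x_1,h-x_1,x_2,h-x_2$. The grid $G_-$ puts $x_1$ and $h-x_2$ in one column, and $G_\times$ puts $x_1$ and $x_2$ in one column. Lemma~\ref{lem:unlink} gives
\[
H_-\cong H_+/(x_1-x_2),\qquad H_\times\cong H_+/(x_1+x_2-h).
\]

Each of these two linear forms acts on the other quotient as $2x_1-h$. This action is injective, since the quotients are free over $\Z[x_1,h]$. So every $S$-linear map between $H_-$ and $H_\times$, in either direction, is zero. The triangle becomes
\[
0\to H_\times\to H_+\to H_-\to0\qquad\text{or}\qquad0\to H_-\to H_+\to H_\times\to0,
\]
for a merge or a split respectively. The edge map is surjective in the first case, and has image $(x_1+x_2-h)H_+$ in the second. It is homogeneous, so it sends $1$ to a generator of the top-degree part of its image. That part is infinite cyclic, which gives \eqref{eq:khmaps} up to sign.
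\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kh}]
By Proposition~\ref{prop:bal} and Lemma~\ref{lem:cube}, we have $\CFL^b(L)\simeq F$ over $R$. Each $\CC(G_I)$ is free over $R$, and so is its homology. By fact (c), it is the direct sum of its homology and a contractible complex, compatibly with both gradings. Cancel the contractible summands. This is a finite process, since the cube filtration is finite. We obtain a homotopy equivalent complex on $\bigoplus_IH_*(\CC(G_I))$, with differential $d_1+d_2+\cdots$. Here $d_r$ raises $|I|$ by $r$, and $d_1$ is the sum of the edge maps on homology.

By Lemma~\ref{lem:edge}, these are the Khovanov maps up to sign. A composite of two maps \eqref{eq:khmaps} is nonzero, and the modules have no $\Z$-torsion. So $d_1^2=0$ forces the product of the signs around each square face to be $-1$. Any two such choices of signs on a cube are related by changing the signs of the vertex generators. We may therefore identify $d_1$ with the Khovanov differential.

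Each $H_*(\CC(G_I))$ has a single parity, since it is generated over $S$ by its infinite cyclic top-degree part. The edge maps are odd and nonzero, so this parity is $|I|$ plus a constant. Hence $d_r=0$ for even $r$.

If $G_I$ has $\ell_I$ circles, then the Khovanov grading $(q-1)/2-i$ of its generator is
\begin{equation}\label{eq:vertex}
\tfrac12\bigl(\ell_I-1-|I|+\Neg(D)\bigr).
\end{equation}
The oriented resolution has $|I|=\Pos(D)$. There, \eqref{eq:vertex} agrees with the grading inherited from $F$, by Lemmas~\ref{lem:unlink} and~\ref{lem:cube}. All edge maps are nonzero and have degree $-1$ in both gradings, so the two gradings agree everywhere. Finally, $d_r$ raises $i$ by $r$ and lowers $\delta$ by $1$, so it raises $q$ by $2r-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Choose diagrams $D_\infty,D_0,D_1$ that differ only at a crossing $v$, and let $F$ be the cube of $D_\infty$. The summands with $I_v=1$ form a subcomplex, and those with $I_v=0$ form the quotient. These are cubes of the same kind for $D_1$ and $D_0$, with the Koszul factor at $v$ included in $K'$. So $\CFL^b(L_\infty)\simeq F$ is the cone of a map from $\CFL^b(L_0)$ to $\CFL^b(L_1)$, up to shifts.

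By \eqref{eq:vertex}, the subcomplex is shifted by $(e_1-1)/2$ and the quotient by $(e_0+e_1)/2$. The connecting map therefore has degree
\[
\frac{e_0+e_1}2-1-\frac{e_1-1}2=\frac{e_0-1}2.
\]
The exact triangle is the long exact sequence of the cone.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
The homotopy equivalence of Theorem~\ref{thm:kh} may be tensored over $R$ with any graded $R$-algebra. Filtering by $i$ then gives a spectral sequence whose $E_2$ page is the homology of $d_1$. The algebras $R$, $R/(V)$, and $R/(U,V)$ give the universal Khovanov complex, the reduced Bar-Natan complex, and the reduced Khovanov complex respectively. This proves the statements about knots, with any coefficients.

For a link and a field $\F$, we obtain
\[
\dim H_*(\CFL^b(L)\otimes_R\F)\le\dim\widetilde{\Kh}(\overline L;\F)=\dim\widetilde{\Kh}(L;\F).
\]
The complex on the left is free over $\F[U_2,\dots,U_\ell]$, with $V_i=-U_i$. Dividing by these $\ell-1$ variables gives the complex for $\widehat{\HFK}(L;\F)$, and each division at most doubles the dimension of the homology. This proves Conjecture~\ref{conj}.
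\end{proof}

\end{document}
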